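\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\one}{\mathbf 1}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Wave operators with singular potentials]{The $L^p$ range of wave operators in $\R^n$ involving singular potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the wave operators of $-\Delta+V$, with $V\in L^{n/2}(\R^n)$ and $n\ge4$, are bounded on $L^p$ for an interval of exponents containing $2n/(n\pm1)$. We also show that they can be unbounded whenever $|1/p-1/2|>(n+4)/2n^2$. For $n\ge100$ we prove boundedness whenever $|1/p-1/2|<(n+4)/2n^2$, which determines the range up to its endpoints. Zero is assumed to be a regular energy, but no spectral assumption is needed for frequencies bounded away from zero.
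\end{abstract}

\maketitle

\section{Introduction and main results}

Our aim is to find the exponents $p$ for which the harmonic analysis of the Laplacian on $L^p(\R^n)$ carries over to Schr\"odinger operators
\begin{equation}\label{HV}
H_V=-\Delta+V(x),\qquad V\in L^{n/2}(\R^n)\ \text{ real-valued}.
\end{equation}
We assume throughout that $n\ge4$.

Huang and Sogge \cite{HS} showed that the uniform Sobolev inequalities of Kenig, Ruiz and Sogge \cite{KRS}, the Stein--Tomas theorem \cite{Tom} and the Strichartz estimates hold for \eqref{HV} at large frequencies. Goldberg \cite{Gol} and Mizutani \cite{Miz} obtained such estimates at all frequencies when zero is \emph{regular}. This means that $u+(-\Delta)^{-1}Vu=0$ has no nontrivial solution in $L^{2n/(n-2)}$. Each of these estimates has its own perturbation argument. To transfer all estimates at once, one needs $L^p$ bounds for the wave operators
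$$W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH_V}e^{it\Delta}.$$
These exist and are complete by a theorem of Ionescu and Schlag \cite{IS}. Thus, if $P_{ac}$ is the projection onto the absolutely continuous subspace of $H_V$,
\begin{equation}\label{inter}
m(H_V)P_{ac}=W_\pm m(-\Delta)W_\pm^*,\qquad m(-\Delta)=W_\pm^*m(H_V)W_\pm.
\end{equation}

To state our main result, let
\begin{equation}\label{thn}
\theta_n=\frac{n+4}{n^2}\ \text{ if } n\ge100,\qquad
\theta_n=\frac{4(n+1)}{n(4n+1)}\ \text{ if } 4\le n<100.
\end{equation}
We call $\chi\in C^\infty(\R)$ a \emph{high frequency cutoff} if it vanishes near $(-\infty,0]$ and equals one near $+\infty$.

\begin{theorem}\label{main}
Let $V$ be as in \eqref{HV} and suppose that $|1-2/p|<\theta_n$. Then for every high frequency cutoff $\chi$,
\begin{equation}\label{high}
\|W_\pm\chi(-\Delta)f\|_p\le C\|f\|_p.
\end{equation}
If zero is regular, then
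\begin{equation}\label{all}
\|W_\pm f\|_p+\|W_\pm^*f\|_p\le C\|f\|_p.
\end{equation}
\end{theorem}

The first value in \eqref{thn} cannot be increased in any dimension.

\begin{theorem}\label{counter}
There are real potentials $V$, supported in the unit ball and with arbitrarily small $L^{n/2}$ norm, for which \eqref{high} and \eqref{all} fail for every $\chi$ and every $p$ with $|1-2/p|>(n+4)/n^2$.
\end{theorem}

So for $n\ge100$ the range is, up to its endpoints,
$$\frac{2n^2}{n^2+n+4}<p<\frac{2n^2}{n^2-n-4}.$$
We do not decide the endpoints, and for $4\le n<100$ a gap remains between the two theorems.

The $L^p$ theory of wave operators goes back to Yajima \cite{Yaj}; see also \cite{FY} and, for recent work on threshold singularities, \cite{CMY}. For $n\ge4$ these results require decay well beyond \eqref{HV}, together with some regularity of $V$. Erdo\u gan, Goldberg and Green \cite{EGG} showed that regularity is needed if $p>2n/(n-3)$. Scale invariant results are known in $\R^3$ for classes smaller than $L^{3/2}$, by Beceanu \cite{Bec} and Beceanu and Schlag \cite{BS}, and for homogeneous potentials \cite{MSZ}, \cite{DGZ}. We know of no earlier bound for the class \eqref{HV} with $n\ge4$ and $p\ne2$.

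By \eqref{inter} we immediately obtain the following.

\begin{corr}
If zero is regular and $p_1,p_2$ are as in Theorem~\ref{main}, then, uniformly over bounded Borel functions $m$,
$$\|m(H_V)P_{ac}\|_{L^{p_1}\to L^{p_2}}\approx\|m(-\Delta)\|_{L^{p_1}\to L^{p_2}}.$$
\end{corr}

Since $\theta_n>1/n$, the exponent $2n/(n-1)$ is allowed in every dimension. This is the critical exponent in the Bochner--Riesz and local smoothing conjectures. By \eqref{inter}, each of these critical estimates holds for $H_V$ on the range of $P_{ac}$ if and only if it holds for $-\Delta$.

Our proof does not assume these conjectures. It combines a weighted restriction theorem of Carbery, Iliopoulou and Wang \cite{CIW}, which rests on refined decoupling \cite{GIOW}, with the Kakeya maximal estimate of Katz and Tao \cite{KT}. The first shows that the part of $V$ which radiates efficiently lies in few tubes. The second controls the incoming rays that cross many of those tubes. Our way of trading an $L^2$ bound against a support bound is modelled on Heo, Nazarov and Seeger \cite{HNS}. We also use Bourgain's bush argument \cite{Bou} and a projective transformation from Tao \cite{Tao}. Writing the resolvent as a wave propagator, and commuting time weights through it, is an idea taken from Beceanu and Goldberg \cite{BG}.

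\section{$L^p$ estimates for wave operators in $\R^n$}

In this section we shall prove Theorem~\ref{main}. Let
$$P=\sqrt{-\Delta},\quad d=\tfrac{n-1}2,\quad 2^*=\tfrac{2n}{n-2},\quad 2_*=\tfrac{2n}{n+2},\quad p_c=\tfrac{2(n+1)}{n-1}.$$
For $\mu>0$ let $R_V(\mu)=(H_V-\mu^2-i0)^{-1}$, and let $E'(\mu)$ be the density of the spectral measure of $P$. We need the following result of Mizutani \cite[\S1.1]{Miz}, which uses \cite{IJ} and is due to \cite{KRS} when $V=0$. The boundary values $R_V(\mu)$ exist as operators $L^{2_*}\to L^{2^*}$, they satisfy the resolvent identities, and
\begin{equation}\label{lap}
\sup_{\mu>\mu_0}\|R_V(\mu)\|_{L^{2_*}\to L^{2^*}}<\infty
\end{equation}
for every $\mu_0>0$, and also for $\mu_0=0$ if zero is regular. Duhamel's formula and Abel summation then give the usual representation
\begin{equation}\label{stat}
W_-f=f-\int R_V(\mu)VE'(\mu)f\,d\mu=\int(1+R_0(\mu)V)^{-1}E'(\mu)f\,d\mu
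\end{equation}
for $\hat f\in C_0^\infty(\R^n\setminus0)$. Since $W_+f=\overline{W_-\bar f}$, it suffices to treat $W_-$. By interpolation with $L^2$ we may assume that
$$\theta=1-2/p\in(1/n,\theta_n),$$
and prove bounds on both $L^p$ and $L^{p'}$.

For $\psi\in C_0^\infty((1/16,16))$ let $U(t)=e^{-itP}\psi(P)$. The function $\psi$ may change from line to line. The kernel of $U(t)$ satisfies
\begin{equation}\label{ker}
|U(t)(x)|\le C_K\langle t\rangle^{-d}\langle|x|-|t|\rangle^{-K}\quad\text{for all }K.
\end{equation}
By Plancherel's theorem in $t$ and the Stein--Tomas theorem,
\begin{equation}\label{ST}
\|U(t)g\|_{L^{p_c}_xL^2_t}\lesssim\|g\|_2.
\end{equation}
If $E$ is a union of lattice unit cubes, let $\cK(E)$ be the best constant in
$$\|e^{-itP}g\|^2_{L^2(\R\times E)}\le\cK(E)\|g\|_2^2,\qquad \operatorname{supp}\hat g\subset\{1/16\le|\xi|\le16\}.$$
The main ingredient is the following theorem about free waves.

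\begin{theorem}\label{key}
Let $0<\theta<\theta_n$. There is a $\delta>0$ such that, if $E$ is a union of $N$ unit cubes, then $\one_E(x)U(t)f(x)$ is a sum of $O(\log^42N)$ linear expressions $\cU f(t,x)$ with the following properties. Each is supported in a set $\R\times E'$, $E'\subset E$, and satisfies
\begin{gather}
\|\cU f\|_{L^2(\R^{1+n})}^2\le\Pi\|f\|_2^2,\label{Pi}\\
\sup_{t,y,\pm}\int\frac{|\cU f(t\pm|x-y|,x)|^2}{(1+|t|+|x-y|)^{n-1}}\,dx\le\Gamma\|f\|_\infty^2,\label{Ga}
\end{gather}
where $E'$, $\Pi$ and $\Gamma$ depend on the term and
\begin{equation}\label{prod}
(\cK(E')\Pi)^{1-\theta}(N\Gamma)^\theta\le CN^{4/n-\delta}.
\end{equation}
\end{theorem}

We postpone its proof to the next section and first derive Theorem~\ref{main} from it, beginning with frequencies of size one.

We write $F(t,x)=\int e^{-it\mu}\tilde F(\mu,x)\,d\mu$ and identify operators that commute with time translations with their multipliers in $\mu$. Fix $\beta\in C_0^\infty((1/2,2))$ with $\sum_{j\in\mathbb Z}\beta(2^{-j}t)=1$ for $t>0$. Take $\psi(\nu)=i/2\nu$ on $[1/8,8]$ and set
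$$\cS_jF(t)=\int\beta(2^{-j}(t-s))U(t-s)F(s)\,ds,\qquad j\ge1.$$
For $\mu$ near $[1/4,4]$, the difference between $R_0(\mu)$ and the multiplier of $\sum_{j\ge1}\cS_j$ has a symbol of order $-2$ in $\xi$ that is smooth in $\mu$. Cutting it off in $\mu$ gives an operator $\cS_0$ with kernel
\begin{equation}\label{S0}
O\bigl(\langle t\rangle^{-K}|x|^{2-n}\langle x\rangle^{-K}\bigr),
\end{equation}
such that $\cS=\sum_{j\ge0}\cS_j$ has multiplier $R_0(\mu)$ on $[1/4,4]$.

Next we fix exponents. Let $b_0=\frac{n+1}{n-1}p$, so that $1/b_0=(1-\theta)/p_c$. Since $1/n<\theta<\frac{n+3}{n(n-1)}$, we have $\frac{2n}{n-1}<p<2^*\le b_0$ and $\frac1{b_0'}-\frac{n-1}{2n}<\frac2n$. Hence we can take $b>b_0$, $r>\frac{2n}{n-1}$ and $\sigma>\frac n2$, as close to these values as we like, with
$$r<p,\qquad \frac1a-\frac1r\le\frac1\sigma,\qquad\text{where } a=b'.$$
With $Q$ ranging over the unit cubes, define
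$$\|F\|_{\cX^k}=\bigl\|\,\|F\|_{L^p_tL^{2^*}_x(\R\times Q)}\bigr\|_{\ell^k},\qquad
\tn V=\bigl\|\,\|V\|_{L^{n/2}(Q)}\bigr\|_{\ell^\sigma}\le\|V\|_{n/2}.$$
Define $\cY^k$ like $\cX^k$, with $2_*$ in place of $2^*$. Let $\gamma=d\theta<1$, $\omega(t)=1+|t|^\gamma$ and
$$X=\omega\cX^r+\cX^b,\qquad Y=\omega\cY^a+\cY^{r'}.$$
By H\"older's inequality, $V$ maps $\cX^r\to\cY^a$, $\cX^b\to\cY^{r'}$ and $X\to Y$, with norm $O(\tn V)$. Also $\psi(P)$ maps $\cY^k\to L^k_xL^p_t$ and $L^k_xL^p_t\to\cX^k$, so for frequency localized operators we may work with ordinary mixed norms.

\begin{lemma}\label{free}
The operator $\cS$ maps $\cY^a\to\cX^r$ and $\cY^{r'}\to\cX^b$, and
\begin{equation}\label{comm}
\|e^{-iht}\cS e^{iht}-\cS\|_{\cY^a\to\cX^b}\lesssim|h|^\gamma,\qquad \|[\cS,\omega]\|_{\cY^a\to\cX^b}\lesssim1.
\end{equation}
In particular $\cS:Y\to X$. Moreover, if $|\eta|\le1$,
\begin{equation}\label{ends}
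\|U(t)f\|_{\omega\cX^b}\lesssim\|f\|_p,\qquad\Bigl\|\int\eta(t)U(-t)F(t)\,dt\Bigr\|_p\lesssim\|F\|_Y.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{S0} and fractional integration, $\cS_0$ maps $\cY^k\to\cX^k$ for all $k$ and satisfies \eqref{comm}. Let $j\ge1$.

Consider the spaces $L^{p_c}_xL^2_t$ and $L^2(\R\times E)$. The map $g\mapsto U(t)g$ sends $L^2$ into them with norms $O(1)$ and $O(\cK(E)^{1/2})$. Let $\mathcal Z_1,\mathcal Z_2$ each be one of these spaces, with corresponding norms $c_1,c_2$. Both spaces are invariant under multiplication by $e^{iht}$. Expanding the time cutoffs in the kernels of $\cS_j$ and $\cS_j^*\cS_j$ in Fourier integrals therefore gives
\begin{equation}\label{L2}
\|\cS_j\|_{\mathcal Z_1^*\to\mathcal Z_2}\lesssim c_1c_2,\qquad\|\cS_j\|_{\mathcal Z_1^*\to L^2_{t,x}}\lesssim2^{j/2}c_1.
\end{equation}
By \eqref{ker} and Minkowski's inequality, for all $1\le k,r_1\le\infty$,
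\begin{equation}\label{L1}
\|\cS_j\|_{L^1_xL^k_t\to L^{r_1}_xL^k_t}\lesssim2^{j(n/r_1-d)}.
\end{equation}
From now on fix $r_1\in[2,\infty]$ by $\frac1r=\frac{1-\theta}2+\frac\theta{r_1}$. Interpolating the second bound in \eqref{L2} with \eqref{L1} for $k=1,\infty$, we see that
$$\|\cS_j\|_{L^{b_0'}_xL^k_t\to L^r_xL^k_t}\lesssim2^{j(n/r-d)},\qquad k=p,\,p'.$$
This is summable in $j$. By duality we obtain the first two assertions.

Interpolating the first bound in \eqref{L2} with the $L^1_x\to L^\infty_x$ case of \eqref{L1} gives $\|\cS_j\|_{\cY^a\to\cX^b}\lesssim2^{-j(\gamma+\delta')}$ for some $\delta'>0$, since $b>b_0$. On $|t|\le2^{j+1}$ the function $e^{-iht}-1$ is the Fourier transform of a measure of mass $O(\min(1,2^j|h|))$. Hence
$$\|e^{-iht}\cS_je^{iht}-\cS_j\|_{\cY^a\to\cX^b}\lesssim\min(1,2^j|h|)\,2^{-j(\gamma+\delta')}.$$
This implies \eqref{comm}, because
\begin{equation}\label{omega}
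\omega(t)=1+c_\gamma\int(1-\cos ht)\,|h|^{-1-\gamma}\,dh.
\end{equation}

By \eqref{ker}, $U(t)$ maps $L^\infty\to\langle t\rangle^dL^\infty_{t,x}$ and $L^1\to\langle t\rangle^{-d}L^\infty_xL^1_t$. Interpolating with \eqref{ST} gives the first bound in \eqref{ends} and $\|\omega U(t)g\|_{L^{b_0}_xL^{p'}_t}\lesssim\|g\|_{p'}$. On $\langle t\rangle\approx2^j$, $U(t)$ maps $L^2\to L^2_{t,x}$ with norm $O(2^{j/2})$ and $L^1\to L^{r_1}_xL^1_t$ with norm $O(2^{j(n/r_1-d)})$. Thus $\|U(t)g\|_{L^r_xL^{p'}_t}\lesssim\|g\|_{p'}$. The second bound in \eqref{ends} follows by duality.
\end{proof}

Lemma~\ref{free} controls every interaction with the potential except the first one. For that one we use Theorem~\ref{key}.

\begin{lemma}\label{first}
If $u=\eta_1(t)U(t)f$ and $|\eta|,|\eta_1|\le1$, then
$$\|\cS(Vu)\|_X+\Bigl\|\int\eta(t)U(-t)Vu(t)\,dt\Bigr\|_p\lesssim\tn V\,\|f\|_p.$$
\end{lemma}

\begin{proof}
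By \eqref{ends}, $Vu\in\omega\cY^{r'}$, and so $\cS_0(Vu)\in\omega\cX^{r'}\subset X$. In the remaining terms both input and output have frequency at most $16$. We may thus replace $V$ by its convolution with a fixed Schwartz function, and then $\|\sup_Q|V|\|_{\ell^\sigma}$ is controlled by the original $\tn V$.

Group the cubes by the dyadic size of $\sup_Q|V|$. It then suffices to take $|V|\le\one_E$, with $E$ a union of $N$ cubes, and to prove the bound $O(N^{2/n-\delta/4}\|f\|_p)$. Here we choose $\sigma$ so that $1/\sigma>2/n-\delta/4$. Let $F=\eta_1V\cU f$, with $\cU$ one of the terms in Theorem~\ref{key}.

By \eqref{ker}, the kernel of $\cS_j$ is an average over $h$, with weight $\langle h\rangle^{-K}$, of integrals over the cones $s=t+h-|x-y|$. So \eqref{Ga} and the Cauchy--Schwarz inequality give
$$|\cS_jF(t,y)|\lesssim(1+2^{-j}|t|)^d\,\Gamma^{1/2}\Bigl(\int_E\langle2^{-j}(x-y)\rangle^{-K}dx\Bigr)^{1/2}\|f\|_\infty.$$
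The $L^k_y$ norm of the square root of the integral is $O(N^{1/2}2^{jn/k})$ for $2\le k\le\infty$.

On $|t|\ge2^j$ we take $k=r_1$ and interpolate with \eqref{Pi} and the second bound in \eqref{L2}. By \eqref{prod},
$$\|\one_{|t|\ge2^j}\cS_jF\|_{\omega\cX^r}\lesssim2^{j(n/r-d)}N^{2/n-\delta/2}\|f\|_p.$$
On $|t|<2^j$ we take $k=\infty$. With $\e'=1-b_0/b$, the first bound in \eqref{L2} and \eqref{L1} yield
$$\|\cS_jF\|_{L^{(1-\theta)b}_xL^2_t}\lesssim N^{\e'}2^{-j\e'}(\cK(E')\Pi)^{1/2}\|f\|_2.$$
Hence
$$\|\one_{|t|<2^j}\cS_jF\|_{\cX^b}\lesssim2^{-j\e'(1-\theta)}N^{2/n-\delta/2+\e'}\|f\|_p.$$
We choose $b$ so that $\e'<\delta/8$, and sum over $j$ and over the terms $\cU$.

Finally, $\int\eta U(-t)F\,dt$ has $L^2$ norm $O((\cK(E')\Pi)^{1/2}\|f\|_2)$. By \eqref{ker} and \eqref{Ga}, its $L^\infty$ norm is $O((N\Gamma)^{1/2}\|f\|_\infty)$. Interpolation completes the proof.
\end{proof}

To allow large potentials we need the following lemma, in which $\e_0>0$ is a small constant independent of $V$.

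\begin{lemma}\label{inv}
Suppose that $\|V\|_{n/2}\le C_0$ and $\|R_V(\mu)\|_{L^{2_*}\to L^{2^*}}\le C_0$ on $[1/4,4]$. Suppose also that either $\tn V\le\e_0$ or $\|V\|_{L^{n/2}(|x|>C_0)}\le\e_0$. Then there is an operator $\cM$, bounded on $\cX^b$ and on $X$ with norms depending only on $C_0$, whose multiplier on $[1/2,2]$ is $(1+R_0(\mu)V)^{-1}$.
\end{lemma}

\begin{proof}
Test Lemma~\ref{free} on $e^{-i\mu t}\phi(\e t)g(x)$ and let $\e\to0$. This shows that, for $\mu\in[1/4,4]$, $R_0(\mu)$ maps $\ell^a(L^{2_*})\to\ell^r(L^{2^*})$ and $\ell^{r'}(L^{2_*})\to\ell^b(L^{2^*})$. It also shows that $R_0(\mu)$ is H\"older continuous of order $\gamma$ as a map $\ell^a(L^{2_*})\to\ell^b(L^{2^*})$.

If $\tn V\le\e_0$ we take $\cM=(1+\cS V)^{-1}$. The Neumann series converges on $X$ and $\cX^b$, and the series for the multiplier converges on $\ell^b(L^{2^*})\supset L^{2^*}$.

Otherwise let $V_1=V\one_{|x|\le C_0}$, $V_2=V-V_1$, $v=|V_1|^{1/2}$, $\varsigma=\operatorname{sgn}V_1$ and $J(\mu)=(1+R_0(\mu)V_2)^{-1}$. Put $G=vR_Vv$ and $G_2=vR_{V_2}v$, which are bounded on $L^2$. The resolvent identities give
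\begin{gather*}
G_2(\mu)-G_2(\mu')=vJ(\mu)\bigl(R_0(\mu)-R_0(\mu')\bigr)(1+V_2R_0(\mu'))^{-1}v,\\
G(\mu)-G(\mu')=(1-G(\mu)\varsigma)\bigl(G_2(\mu)-G_2(\mu')\bigr)(1-\varsigma G(\mu')).
\end{gather*}
Since $v\in L^n$ has bounded support, $G$ is H\"older continuous of order $\gamma$.

Let $\chi_1\in C_0^\infty((1/4,4))$ equal one on $[1/2,2]$. Split the kernel of the multiplier $\chi_1G$ smoothly into pieces with $\langle t\rangle\approx2^l$. The $l$-th piece has norm $O(2^{-l\gamma})$ on $L^2_tL^2_x$ and $O(2^{l(1-\gamma)})$ on $L^\infty_tL^2_x$. As $\gamma>\theta$, it follows that $\chi_1G$ is bounded on $L^p_tL^2_x$. Now
$$(1+R_0V)^{-1}=J-JR_0\,(V_1-\varsigma vGv\varsigma)\,J,$$
and $J$ is the multiplier of $(1+\cS V_2)^{-1}$. So $\cM_1=\chi_1(1+R_0V)^{-1}$ is bounded on $\cX^r$ and on $\cX^b$.

We take $\cM=\cM_1\chi_1$. Since $\cM_1(1+\cS V)=(1+\cS V)\cM_1=\chi_1$, we have
$$\cM\,\omega=\chi_1\omega\cM_1-\cM_1[\cS,\omega]V\cM_1+\cM_1[\chi_1,\omega].$$
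By \eqref{comm} the right side maps $\cX^r$ into $X$, as required. To justify the identity, first replace $\omega$ by the bounded function obtained by restricting \eqref{omega} to $|h|>\e$. All the bounds are uniform in $\e$, and we let $\e\to0$.
\end{proof}

\begin{proposition}\label{unit}
Let $V$ be as in Lemma~\ref{inv} and let $B\in L^{n/2}$. Then the operator $A=\int\beta(\mu)R_V(\mu)BE'(\mu)\,d\mu$ has norm $O(\|B\|_{n/2})$ on $L^p$ and on $L^{p'}$.
\end{proposition}

\begin{proof}
Let $f$ be a Schwartz function and $u=e^{-itP}\beta(P)f$. The resolvent identity gives $Af=\cS F|_{t=0}$, where
$$F=Bu-V\cM\cS(Bu).$$
By Lemmas~\ref{first} and~\ref{inv}, the second term is in $Y$, with norm $O(\|B\|_{n/2}\|f\|_p)$. The contribution of $\sum_{j\ge1}\cS_j$ has the form $\int\eta(t)U(-t)F(t)\,dt$, so it is bounded in $L^p$ by \eqref{ends} and Lemma~\ref{first}. Also $F\in\omega\cY^2$, so that $\cS_0F|_{t=0}\in\ell^2(L^{2^*})\subset L^p$.

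The transpose of $A$ is $\int\beta(\mu)E'(\mu)BR_V(\mu)\,d\mu$. It sends $f$ to
$$\int e^{itP}\beta(P)\,B\bigl(u-\cM\cS(Vu)\bigr)(t)\,dt,\qquad u=\cS(\delta_{t=0}\otimes f).$$
Here $u$ is the sum of a wave $\eta_1(t)U(t)f$ and of $\cS_0(\delta_{t=0}\otimes f)$, and the latter lies in $\cX^p\subset X$ by \eqref{S0}. The same three lemmas therefore bound the transpose on $L^p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $P_k=\beta(2^{-k}P)$ and
$$A_k[B]=\int\beta(2^{-k}\mu)R_V(\mu)BE'(\mu)\,d\mu,$$
so that $(I-W_-)P_k=A_k[V]$. We consider $k\ge k_0$ when proving \eqref{high}, and all $k\in\mathbb Z$ when zero is regular.

The rescaled potentials $V_k=4^{-k}V(2^{-k}\,\cdot\,)$ satisfy the hypotheses of Lemma~\ref{inv} with a single $C_0$. Indeed, we have \eqref{lap}, and $\tn{V_k}\to0$ as $k\to\infty$ because $\sigma>n/2$. For $k$ bounded above, the tails of $V_k$ are uniformly small in $L^{n/2}$. So $A_k[B]$ has norm $O(\|B\|_{n/2})$ on $L^p$ and $L^{p'}$, uniformly in $k$.

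Using the decreasing rearrangement, write $V=\sum_{j\in\mathbb Z}c_jB_j$, where $|B_j|\le4^j$, $B_j$ vanishes off a set of measure $2^{-nj}$, and $(c_j)\in\ell^{n/2}$. We claim that, for some $\delta_1>0$,
\begin{equation}\label{gain}
\|P_lA_k[B_j]\|_{L^2\to L^2}\lesssim2^{-|l-k|-\delta_1|j-k|}.
\end{equation}
By scaling we may take $k=0$. Then $A_0[B_j]f=\int R_0(\mu)F_\mu\,d\mu$, with
$$F_\mu=\beta(\mu)(1-VR_V(\mu))B_jE'(\mu)f.$$
We have $\|B_j\|_s\le2^{j(2-n/s)}$ for $s$ on either side of $n/2$. So H\"older's inequality and the Stein--Tomas theorem give $\|F\|_{L^2_\mu L^{2_*}_x}\lesssim2^{-\delta_1|j|}\|f\|_2$.

If $|l|\ge5$, Bernstein's inequality gives $\|P_lR_0(\mu)\|_{L^{2_*}\to L^2}\lesssim2^{-|l|}$, which proves \eqref{gain}. If $|l|<5$ we use duality and
$$\|R_0(\mu)^*P_lg\|_{L^2_\mu([1/2,2];L^{2^*})}\lesssim\|g\|_2.$$
This follows from the Stein--Tomas theorem and the boundedness of the Hilbert transform on $L^2(\R;L^{2^*})$.

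Interpolate \eqref{gain} with the uniform bound for a slightly larger $p$, and sum over $j$. On both $L^p$ and $L^{p'}$ we get
$$\|P_lA_k[V]\|\lesssim2^{-\delta_2|l-k|}\,\tilde c_k,\qquad(\tilde c_k)\in\ell^{n/2}\subset\ell^{2/\theta}.$$
Let $\tilde P_k=P_{k-1}+P_k+P_{k+1}$. By Littlewood--Paley theory and H\"older's inequality,
$$\Bigl\|\sum_kA_k[V]f\Bigr\|_p\lesssim\Bigl(\sum_k\tilde c_k^{\,2}\|\tilde P_kf\|_p^2\Bigr)^{1/2}\lesssim\Bigl(\sum_k\|\tilde P_kf\|_p^p\Bigr)^{1/p}\lesssim\|f\|_p.$$
On $L^{p'}$ the same argument applies, with $\ell^{p'}$ and $\ell^2$ in place of $\ell^2$ and $\ell^p$. This proves \eqref{high} and \eqref{all}.
\end{proof}

\section{Estimates for free waves on sets of finite measure}

In this section we shall prove Theorem~\ref{key}. We require two published results.

The first is the theorem of Carbery, Iliopoulou and Wang \cite{CIW}. For every ball $B_R$, $R\ge1$, every weight $h\ge0$ and every $\e>0$,
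\begin{equation}\label{CIW}
\int_{B_R}|\widehat{g\,d\sigma}|^2h\le C_\e R^\e\sup_T\Bigl(\int_Th^{\frac{n+1}2}\Bigr)^{\frac2{n+1}}\|g\|_{L^2(S^{n-1})}^2,
\end{equation}
where $T$ ranges over the tubes of length $R$ and radius $R^{1/2}$.

The second is the estimate of Katz and Tao \cite{KT} for the Kakeya maximal function over tubes of length one and radius $\nu$:
\begin{equation}\label{KT}
\|f^*_\nu\|_{L^{n+3/4}(S^{n-1})}\le C_\e\,\nu^{-\frac{3(n-1)}{4n+3}-\e}\|f\|_{L^{(4n+3)/7}(\R^n)}.
\end{equation}

Let $Z=N^\e$, with $\e>0$ small. We write $A\lessapprox B$ if $A\le C_\e Z^CB$, with $C$ depending only on $n$. An error is \emph{negligible} if it carries a factor $O(N^{-K})$ for every $K$. We first cover $E$ by tubes.

\begin{lemma}\label{tubes}
For dyadic $1\le\la\le N^{2/(n+1)}$ let
\begin{equation}\label{par}
M=N\la^{-\frac{n+1}2},\qquad w=\la^{1/2}M^{\frac1{n-1}},\qquad\text{so that}\quad Nw^{1-n}=\la.
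\end{equation}
There is a partition $E=\bigcup E_\la$ such that $\cK(E_\la)\lessapprox\la$ and every cube of $E_\la$ meets one of at most $M$ tubes of length $w^2$ and radius $w$.
\end{lemma}

\begin{proof}
We go through the values of $\la$ in decreasing order. At each stage, as long as some tube of the stated size meets at least $\la^{(n+1)/2}$ remaining cubes, we move those cubes into $E_\la$. This uses at most $M$ tubes, and after the stage $\la=1$ nothing remains.

By \eqref{ST}, $\cK(E)\lesssim N^{2/(n+1)}$. So it suffices to show that the set $E''$ remaining after stage $\la$ has $\cK(E'')\lessapprox\la$. By Plancherel's theorem in $t$, we must bound the extension operators of spheres of radius $\approx1$ as maps into $L^2(E'')$. Use $TT^*$ and cubes of side $w^2$. Neighboring cubes contribute $\lessapprox\la$ by \eqref{CIW}. Between the other cubes the kernel is $O(w^{1-n})$, so by Schur's test they contribute $O(Nw^{1-n})=O(\la)$.
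\end{proof}

Fix $\la$. Note that $w^{n-1}\le N\le w^{n+1}$. Tile $\R^n$ by cubes $q$ of side $w$ with centers $x_q$, and let $\cQ$ consist of those that meet $E_\la$. By Lemma~\ref{tubes},
\begin{equation}\label{count}
\#\{q\in\cQ:|x_q-y|\le\ell w\}\lesssim M\min(\ell,w),\qquad y\in\R^n,\ \ell\ge1.
\end{equation}

We now define the decomposition. For dyadic $1\le L\le w$ let $J_L=\{Lw\le|t|<2Lw\}$. We enlarge $J_1$ to include $|t|<w$, and we enlarge the last $J_L$ to include all larger $|t|$. For each $L$, cover $S^{n-1}$ by caps $\tau$ of radius $1/L$ with centers $e_\tau$. Let $\chi_\tau$ be an associated homogeneous partition of unity and $u_\tau=U(t)\chi_\tau(D)f$.

Let $\rho_L=\max(1,Z^{-5}L)$. Given $q\in\cQ$, a cap $\tau$ and a dyadic $\rho\le\rho_L$, count the $q'\in\cQ$ such that $x_{q'}$ lies within $Z^2w$ of the line $x_q+\R e_\tau$ and
$$\rho w\le|x_{q'}-x_q|<2\rho w.$$
The lower bound is omitted when $\rho=1$. Choose a $\rho$ that maximizes this count. We put $(q,\tau)$ in the \emph{class} $(L,\kappa,\rho)$ if the maximum lies in $[\kappa,2\kappa)$, with $\kappa$ dyadic. Clearly $1\le\kappa\lessapprox\rho$.

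There is one exception. When $L$ has its last value, call $(q,\tau)$ \emph{remote} if some $q'\in\cQ$ has $|x_{q'}-x_q|\ge w^2$ and $x_{q'}-x_q$ makes an angle at most $Z^2/w$ with $\pm e_\tau$. The remote pairs with $w\kappa<\la$ are removed from their classes and form one further class, the \emph{remote class}.

For a given class, let $\Theta_q$ be the set of $\tau$ for which $(q,\tau)$ belongs to it, and define
$$u_q=\sum_{\tau\in\Theta_q}u_\tau,\qquad\cU f(t,x)=\one_{J_L}(t)\one_{E_\la}(x)\,u_q(t,x)\quad\text{for }x\in q.$$
These operators add up to $\one_{E_\la}U(t)$. In all there are $O(\log^42N)$ of them.

\begin{proposition}\label{class}
For the class $(L,\kappa,\rho)$ let
$$m=\min(1,\,M\rho^{2-n}\kappa^{-1}),\qquad\bar m=\min(m,\,M^{3/4}\rho^{19/4}\kappa^{-n-3/4}).$$
Then \eqref{Pi} and \eqref{Ga} hold with
\begin{equation}\label{cl}
\Pi\lessapprox w\kappa,\qquad\Gamma\lessapprox\min\bigl(Mw^3m,\ Mw^2\bar m^{\frac{n-3}{n-1}}\bigr).
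\end{equation}
For the remote class they hold with $\Pi\lessapprox\la$ and $\Gamma\lessapprox M^2w^{5-n}$.
\end{proposition}

Before proving this, let us see how it implies Theorem~\ref{key}.

\begin{proof}[Proof of Theorem~\ref{key}]
In every case $\la\Pi\lessapprox\la w^2\le N^{4/(n+1)}$. So it is enough to show that
\begin{equation}\label{goal}
(\la\Pi)^{1-\theta}(N\Gamma)^\theta\lessapprox N^{4/n}\qquad\text{for }\theta=\theta_n.
\end{equation}
A geometric mean of the two bounds then gives \eqref{prod} for smaller $\theta$, once $\e$ is small. Put $\Omega=M^{1/(n-1)}$, so that $w=\la^{1/2}\Omega$ and $N^{4/n}=\la^{2+2/n}\Omega^{4(n-1)/n}$.

For the remote class, the left side of \eqref{goal} is $\lessapprox\la^{2+\theta}\Omega^{(2n+2)\theta}$. This is acceptable, since $\theta_n\le\frac{2(n-1)}{n(n+1)}$ in both cases of \eqref{thn}.

\emph{The case $n\ge100$.} Let $\theta'=\frac{n-3}{n-1}\theta$. By \eqref{cl}, the left side of \eqref{goal} is
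$$\lessapprox\la^{\frac32+\frac{n\theta}2}\,M^{\frac{1+\theta}{n-1}+2\theta}\,\kappa^{1-\theta}\bar m^{\theta'}.$$
The exponent of $\la$ is exactly $2+2/n$. Take the geometric mean of the two nontrivial bounds for $\bar m$ and use $\kappa\lessapprox\rho$. This gives
$$\bar m\lessapprox M^{7/8}\kappa^{-(n-5/2)}.$$
We have $1-\theta\le(n-\frac52)\theta'$, since this amounts to $n^2-23n+52\ge0$. As $M^{7/8}/\bar m\ge1$, it follows that $\kappa^{1-\theta}\bar m^{\theta'}\lessapprox M^{7\theta'/8}$. Finally,
$$\frac{1+\theta}{n-1}+2\theta+\frac78\theta'\le\frac4n$$
is equivalent to $n^2-95n+116\ge0$. This proves \eqref{goal}.

\emph{The case $4\le n<100$.} We use only $\Gamma\lessapprox Mw^3m$. Since $m\lessapprox\min(1,(\Omega/\kappa)^{n-1})$ and $\theta>1/n$, we have $\kappa^{1-\theta}m^\theta\lessapprox\Omega^{1-\theta}$. Alternatively, we may leave $\one_{E_\la}U(t)$ undivided. Then $\Pi\lessapprox\la$, and summing over the classes gives $\Gamma\lessapprox Mw^3$. (For the remote class, use \eqref{crude} below with $m=1$.) With the better of the two choices, the left side of \eqref{goal} is
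$$\lessapprox\min(\la^{3/2}\Omega^2,\la^2)^{1-\theta}\bigl(\la^{(n+4)/2}\Omega^{2n+1}\bigr)^\theta.$$
The logarithms are piecewise linear, so we need only compare with $N^{4/n}$ when $\Omega=1$, when $\la=\Omega^4$ and when $\la=1$. The resulting conditions are
$$\theta\le\frac{n+4}{n(n+1)},\qquad\theta\le\frac{4(n+1)}{n(4n+1)},\qquad\theta\le\frac{4(n-1)}{n(2n+1)}.$$
All three hold for $\theta=\theta_n$.
\end{proof}

It remains to prove Proposition~\ref{class}. We use the standard localization of wave kernels. Let $\alpha\ge1/w$, and let $\chi^\alpha$ be a homogeneous cutoff adapted to a cap of radius $\alpha$ about $e$. For $|t|\ge\alpha^{-2}$, stationary phase shows that the kernel of $U(t)\chi^\alpha(D)$ is
\begin{equation}\label{K2}
O\bigl(|t|^{-d}\langle|x|-|t|\rangle^{-K}\langle\alpha^{-1}|x/t-e|\rangle^{-K}\bigr).
\end{equation}
For $|t|\le\alpha^{-2}$ it decays rapidly at scale $1/\alpha$ away from $te$. So for every $t$, up to an error whose $L^1$ norm is a negligible multiple of $\langle t\rangle^d$, the kernel is supported where
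\begin{equation}\label{K1}
\bigl||x|-|t|\bigr|\le Zw,\qquad|x-te|\le Z(\alpha|t|+w).
\end{equation}
All our sums have $O(N^C)$ terms and all our bounds are at least $N^{-C}$. So negligible errors are harmless, and we omit them.

\begin{proof}[Proof of the bounds for $\Pi$]
Multiply by a bump function adapted to $q$ whose spectrum lies in a ball of radius $c/w$. The products with the $u_\tau$ have boundedly overlapping spectra, and so
\begin{equation}\label{orth}
\|u_q(t)\|_{L^2(q)}^2\lesssim\sum_{\tau\in\Theta_q}\|u_\tau(t)\|^2_{L^2(B(x_q,Zw))}.
\end{equation}
Let $I$ be an interval of length $\rho_Lw$ starting at $t_0$. By \eqref{K1} and conservation of the $L^2$ norm, for $t\in I$ each term on the right is bounded by the mass of $u_\tau(t_0)$ in
$$B\bigl(x_q-(t-t_0)e_\tau,\ CZw\bigr).$$
Fix $\tau$ and a point $z$. For each $q$, the point $z$ lies in this ball for a set of times of length $O(Zw)$. This happens for $\lessapprox\kappa$ cubes $q$ with $\tau\in\Theta_q$. Indeed, if we pick one of them, all but $\lessapprox1$ of the others are counted in the definition of its class. Integrating over $I$ and summing over $q$ and $\tau$, we obtain
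\begin{equation}\label{loc}
\|\cU f\|^2_{L^2(I\times\R^n)}\lessapprox w\kappa\|f\|_2^2.
\end{equation}
The same then holds for intervals of length $O(Lw)$. This finishes the proof unless $L$ has its last value. For the remote class, \eqref{loc} holds with $\la$ in place of $w\kappa$.

For the last value of $L$ consider $\cU\cU^*$, and divide time into intervals of length $w^2$. Pairs of intervals at distance $O(w^2)$ are handled by \eqref{loc}. For the other pairs, \eqref{K2} shows that the kernel is
$$O\bigl(|t-t'|^{-d}\langle|x-x'|-|t-t'|\rangle^{-K}\bigr),\qquad x,x'\in E_\la.$$
By Schur's test they contribute $O(Nw^{1-n})=O(\la)$. This suffices for the remote class and whenever $w\kappa\ge\la$. The other classes contain no remote pair, and for them the angular decay in \eqref{K2} makes this contribution negligible.
\end{proof}

\begin{proof}[Proof of the bounds for $\Gamma$]
Let $\|f\|_\infty=1$. Fix $t$, $y$ and the sign, and put
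$$s(x)=t\pm|x-y|,\qquad T(x)=1+|t|+|x-y|.$$
By Sobolev's inequality in time, a wave $u$ of frequency $\approx1$ satisfies
\begin{equation}\label{sob}
\int_B|u(s(x),x)|^2\,dx\lesssim\ell\,\|u(0)\|_2^2
\end{equation}
on any ball $B$ of radius $\ell\ge1$.

The region $T(x)\lesssim w$ contributes only if $L\lesssim1$, in which case $m,\bar m\gtrapprox1$. By \eqref{ker}, its part with $\langle x-y\rangle\approx\ell$ depends only on the values of $f$ in a shell of measure $\lessapprox\ell T^{n-1}$. By \eqref{sob}, this region contributes $\lessapprox w^2$ to \eqref{Ga}, which is acceptable.

On each remaining cube, $T(x)\approx T_q=T(x_q)\gtrsim w$. We need only consider cubes on which $s(x)$ takes some value $s_q\in J_L$. Let $\Gamma_q$ be the contribution of $q$ to \eqref{Ga}, and let
$$\mu_q=(wT_q^{n-1})^{-1}\|u_q(s_q)\|^2_{L^2(B(x_q,CZw))}.$$
By \eqref{K1}, the values of $u_q$ over $q$ at times $s_q+O(w)$ depend only on the restriction of $u_q(s_q)$ to this ball. Hence \eqref{sob} gives
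\begin{equation}\label{crude}
\Gamma_q\lesssim w^2\mu_q.
\end{equation}

\emph{The bush estimate.} By \eqref{K1} again, $u_q(s_q)$ depends on this ball only on the values of $f$ in the set $S_q$ of points $z$ with
$$\bigl||z-x_q|-|s_q|\bigr|\lesssim Zw,\qquad|x_q-z-s_qe_\tau|\lesssim Z(|s_q|/L+w)\ \text{ for some }\tau\in\Theta_q.$$
Therefore
$$\mu_q\lesssim(wT_q^{n-1})^{-1}|S_q|\lessapprox L^{1-n}\,\#\Theta_q.$$
A cube at distance $\approx\rho w$ from $q$ is counted for $\lessapprox(L/\rho)^{n-1}$ caps, and by \eqref{count} there are $O(M\rho)$ such cubes. So $\kappa\,\#\Theta_q\lessapprox M\rho(L/\rho)^{n-1}$, and
\begin{equation}\label{bush}
\mu_q\lessapprox m.
\end{equation}
For the remote class, the same count gives $\mu_q\lessapprox Mw^{2-n}$. Since $\#\cQ\lesssim Mw$, \eqref{crude} now yields the first bound for $\Gamma$ in \eqref{cl}, and the bound for the remote class.

\emph{The Kakeya estimate.} Let $\ell_q=\min(w,1+|x_q-y|/w)$. We claim that
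\begin{equation}\label{avg}
\sum_{\ell_q\le\ell}\mu_q\lessapprox M\ell\,\bar m,\qquad1\le\ell\le w.
\end{equation}
By \eqref{count} and \eqref{bush} this holds with $m$ in place of $\bar m$. That is enough if $\rho\le Z^4$, since then $\bar m\gtrapprox1$. So assume $\rho>Z^4$, in which case $L\ge Z^5\rho$.

Group the cubes $q$ into lattice cubes $B$ of side $\rho w$ with centers $x_B$. Let $M_B\lesssim M\rho$ be the number of cubes of $\cQ$ within $C\rho w$ of $B$, and let $S_B=\bigcup_{q\subset B}S_q$. The times $s_q$ with $q\subset B$ are within $O(\rho w)$ of one another. They have a common size $T'$, with $Z^5\rho w\lesssim T'\lesssim T_q$, and the $T_q$ are comparable.

Replace $f$ by $f\one_{S_B}$, use the analog of \eqref{orth}, and sort the $s_q$ into $O(\rho)$ intervals of length $w$. For each interval and each $\tau$, the sum over $q$ is controlled by the conserved $L^2$ norm of $u_\tau$. Thus
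\begin{equation}\label{muB}
\sum_{q\subset B}wT_q^{n-1}\mu_q\lessapprox\rho\,|S_B|.
\end{equation}

The set $S_B$ lies in a shell about $x_B$ of radius $T'$ and thickness $\lessapprox\rho w$. Through each $z\in S_B$ there is a line passing within $O(Z^3w)$ of $\kappa$ of the $M_B$ centers; we call such a line \emph{rich}. Rescale $B$ to unit size and apply \eqref{KT}, with $\nu\approx Z^3/\rho$, to the indicator of the $C\nu$-neighborhood of the centers. The powers of $\rho$ cancel, and we find that the directions of rich lines have measure $\lessapprox m_B$, where
$$m_B=M_B^{7/4}\kappa^{-n-3/4}.$$

If $T'>\rho^2w$, then $z-x_B$ is itself the direction of a rich line, so $|S_B|\lessapprox\rho wT'^{\,n-1}m_B$. If $T'\le\rho^2w$, we divide $S_B$ into $O(1)$ parts, and in each we choose coordinates with $x_B=0$ and $z_n\approx T'$. For $h\approx T'$, the map
$$x\mapsto\frac{hx}{h-x_n}$$
is uniformly bi-Lipschitz on $|x|\le C\rho w$. It sends the lines through $z=(z',h)$ to lines parallel to $z$. Applying \eqref{KT} to the images of the centers, we see that the slice $z_n=h$ has measure $\lessapprox T'^{\,n-1}m_B$. In both cases,
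$$|S_B|\lessapprox\rho^2wT'^{\,n-1}m_B.$$
With \eqref{muB} this gives
$$\sum_{q\subset B}\mu_q\lessapprox\rho^3(M\rho)^{3/4}\kappa^{-n-3/4}M_B.$$
By \eqref{count}, the sum of $M_B$ over those $B$ that contain a cube with $\ell_q\le\ell$ is $O(M\ell\rho)$. This proves \eqref{avg}.

\emph{A trace estimate.} We now improve \eqref{crude} for waves that cross the cone transversally. Let $e_q=\nabla s(x_q)$ and $\alpha\ge C_1/\ell_q$, with $C_1$ large. Suppose that the frequencies of a wave $u=e^{-itP}u(0)$ have size $\approx1$ and make an angle at least $\alpha$ with $e_q$. Then
\begin{equation}\label{trace}
\int_q|u(s(x),x)|^2\,dx\lesssim\alpha^{-2}\|u(0)\|_2^2.
\end{equation}
To see this, let $C_*^2<\infty$ be the best constant for such waves. Since $|\xi-|\xi|e_q|\gtrsim\alpha$, we can write
$$u=\sum_i(\partial_i+e_{q,i}\partial_t)u_i,$$
with waves $u_i$ of the same kind and $\|u_i(0)\|_2\lesssim\alpha^{-1}\|u(0)\|_2$. On the cone, the $i$-th term equals
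$$\partial_i\bigl[u_i(s(x),x)\bigr]+(e_{q,i}-\partial_is)\,\partial_tu_i.$$
The first expression is $O(\|u_i(0)\|_2)$ in $L^2$, because the energy flux through a light cone is at most the total energy. Also $|e_q-\nabla s|\lesssim\alpha/C_1$ on $q$. So $C_*\le C\alpha^{-1}+CC_*/C_1$, which proves \eqref{trace}.

Split $u_q$ smoothly according to the angle between its frequency and $e_q$. There are dyadic pieces with angle $\approx\alpha\ge C_1/\ell_q$, and an innermost piece with angle $\lesssim\alpha=1/\ell_q$. In all cases $\alpha T_q\gtrsim w$. So by \eqref{K1}, near $q$ each piece depends only on the values of $f$ in a set of measure $\lessapprox w(\alpha T_q)^{n-1}$. Its mass near $q$ at time $s_q$ is therefore
$$\lessapprox wT_q^{n-1}\min(\mu_q,\alpha^{n-1}).$$
We apply \eqref{sob} to the innermost piece and \eqref{trace} to the others, and obtain
$$\Gamma_q\lessapprox w\,\mu_q^{\frac{n-3}{n-1}}+w^2\min(\mu_q,\ell_q^{1-n}).$$
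By H\"older's inequality, \eqref{count} and \eqref{avg}, the first terms add up to $\lessapprox Mw^2\bar m^{(n-3)/(n-1)}$. The second terms with $\ell_q\approx\ell$ add up to
$$\lessapprox w^2M\ell\min(\bar m,\ell^{1-n})\le Mw^2\bar m^{\frac{n-2}{n-1}}.$$
Summing over dyadic $\ell\le w$ gives the second bound for $\Gamma$ in \eqref{cl}.
\end{proof}

\section{Counterexamples for Schr\"odinger operators with singular potentials}

In this section we shall prove Theorem~\ref{counter}. The example is a potential on a single tube which scatters waves from many directions into one short pulse. It corresponds to $M=\kappa=1$ in the previous section. We work with $W_+$, for which \eqref{stat} holds with $R_0(\mu)^*$ in place of $R_0(\mu)$. The term linear in $V$ of $\langle W_+f,g\rangle$ is $i\int Vh$, where
$$h(x)=\int_0^\infty e^{it\Delta}f\ \overline{e^{it\Delta}g}\,dt.$$

\begin{lemma}\label{born}
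For large $w$ there are Schwartz functions $f,g$, with spectra in $\{1/2<|\xi|<2\}$, such that for $1\le p\le\infty$
$$\|f\|_p\lesssim w^{2n/p},\qquad\|g\|_p\approx w^{n/p},\qquad\|h\|_{n/(n-2)}\gtrsim w^{\frac{n+1}2+\frac{(n+1)(n-2)}n}.$$
\end{lemma}

\begin{proof}
Take $\phi\ge0$ with $\phi(0)>0$ and $\hat\phi\in C_0^\infty$, and let $\phi_s=e^{is\Delta}\phi$. For $|\xi|=1$, the packet $\phi_{z,\xi}(x)=e^{i\xi\cdot x}\phi((x-z)/w)$ satisfies
$$e^{it\Delta}\phi_{z,\xi}=e^{i(\xi\cdot x-t)}\,\phi_{t/w^2}\bigl((x-z-2t\xi)/w\bigr).$$
Let $g=\phi_{0,e_1}$. Fix a small $c>0$, and let $t_k=kw$ for integers $cw\le k\le2cw$. Let $\xi$ run over a maximal $1/w$-separated subset of $\{\xi\in S^{n-1}:\xi_1\le0\}$, and set
$$f=\sum_{k,\xi}\pm\,\phi_{z(k,\xi),\xi},\qquad z(k,\xi)=2t_k(e_1-\xi).$$
There are $\approx w^n$ centers $z(k,\xi)$, and they are $\gtrsim w$ apart. This gives the bound for $f$, for any choice of signs.

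Write $h=\sum\pm h_{k,\xi}$ accordingly. At $x=2t_ke_1+wx'$, the substitution $t=t_k+ws$ gives
$$|h_{k,\xi}(x)|=w\Bigl|\int_{-k}^\infty\phi_{t/w^2}(x'-2s\xi)\,\overline{\phi_{t/w^2}(x'-2se_1)}\,ds\Bigr|.$$
For $t\le3cw^2$ we have $\phi_{t/w^2}=\phi+O(c\langle\,\cdot\,\rangle^{-2})$. Larger times contribute $o(1)$ to the integral, since $\phi_s(y)$ decays rapidly for $|y|\ge Cs$. Hence, if $c$ is small, $|h_{k,\xi}|\gtrsim w$ on a ball of radius $\approx w$ about $2t_ke_1$.

There are $\approx w^{n-1}$ directions $\xi$, so $(\sum|h_{k,\xi}|^2)^{1/2}\gtrsim w^{(n+1)/2}$ on a set of measure $\approx w^{n+1}$. Khintchine's inequality provides signs for which the last bound holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
Let $p>2$ and suppose that $\theta=1-2/p>(n+4)/n^2$. By Lemma~\ref{born} and duality, there is a real $V_w\in C_0^\infty$ with $\|V_w\|_{n/2}=1$ and
\begin{equation}\label{low}
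\Bigl|\int V_wh\Bigr|\gtrsim w^{\delta}\cdot w^{2n/p}\|g\|_{p'},\qquad\delta=\frac n2\Bigl(\theta-\frac{n+4}{n^2}\Bigr)>0.
\end{equation}

Let $\mathcal B$ be a small closed ball about the origin in the space of real $L^{n/2}$ functions supported in $|x|\le1$. For $V\in\mathcal B$, the Neumann series in \eqref{stat} converges. Let $\mathcal B_K$ be the set of $V\in\mathcal B$ such that $\|W_+F\|_p\le K\|F\|_p$ whenever $\hat F\in C_0^\infty(|\xi|>K)$. By \eqref{stat}, $\mathcal B_K$ is closed. We claim that it has empty interior.

Suppose not. Then there are $V_0$ and $\e>0$ such that $V_0+z\la^2V_w(\la\,\cdot\,)\in\mathcal B_K$ for all $z\in[-\e,\e]$, all $w$ and all sufficiently large $\la$. Rescale, so that the potential becomes $\la^{-2}V_0(\cdot/\la)+zV_w$. As $\la\to\infty$, multiplication by the first term tends to zero strongly as an operator $L^{2^*}\to L^{2_*}$. So \eqref{stat} shows that
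$$\Phi(z)=\int\bigl\langle(1+zR_0(\mu)^*V_w)^{-1}E'(\mu)f,\,g\bigr\rangle\,d\mu$$
satisfies $|\Phi(z)|\lesssim Kw^{2n/p}\|g\|_{p'}$ on $[-\e,\e]$.

If $\e$ is small, $\Phi$ is holomorphic and $O(w^C)$ on $|z|\le2\e$. So on $[-\e,\e]$ it differs by $O(1)$ from its Taylor polynomial of degree $C'\log w$. Bernstein's inequality for polynomials then gives
$$\Bigl|\int V_wh\Bigr|=|\Phi'(0)|\lesssim\e^{-1}K\,(\log w)\,w^{2n/p}\|g\|_{p'}.$$
For large $w$ this contradicts \eqref{low}, and the claim follows.

The same argument works on $L^{p'}$, since interchanging $f$ and $g$ only replaces $h$ by $\bar h$. By Baire's theorem, some $V\in\mathcal B$ lies in none of these sets, for any integer $K$ and any rational $p$ with $|1-2/p|>(n+4)/n^2$. Interpolation with $L^2$ extends the failure to all such $p$, and complex conjugation gives it for $W_-$.
\end{proof}

\end{document}
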